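\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\pt}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\sD}{\mathsf D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\bS}{\bar S}
\newcommand{\bA}{\mathbf A}
\newcommand{\bq}{\mathbf q}
\newcommand{\Af}{A^{\rm free}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

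\begin{document}
\title[Large data scattering for massive MKG]{Decay and scattering for the massive Maxwell-Klein-Gordon equation on $\R^{4+1}$ with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy critical massive Maxwell-Klein-Gordon equation on $\R^{4+1}$ for smooth data of arbitrary size and charge which are electrostatic outside a ball. We show that the solution is global and has finite $L^3_{t,x}$ scattering norm. Its electromagnetic energy on hyperboloids decays almost at the linear rate, and the scalar field has the asymptotics of a free Klein-Gordon wave.

The main step is an almost conservation law for the number of particles. We express it through a damped auxiliary field and prove it in small Lorentz frames that follow the matter. The proof combines the small data estimates of Gavrus with large data bounds for the two-species Schr\"odinger-Poisson system.
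\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{massive Maxwell-Klein-Gordon} equation (MKG) couples a complex scalar $\phi$ to a real one-form $A$. On $\R^{4+1}$, with signature $(-,+,+,+,+)$ and the mass scaled to one, it reads
\begin{equation}\label{MKG}
D^\alpha D_\alpha\phi=\phi,\qquad \pt^\beta F_{\beta\alpha}=J_\alpha[\phi],
\end{equation}
where $D=\pt+iA$, $F=dA$ and $J_\alpha[z]=\Im(\bar zD_\alpha z)$. Solutions related by $(A,\phi)\mapsto(A-d\theta,e^{i\theta}\phi)$ are gauge equivalent. In this dimension the conserved energy is critical.

A data set consists of the values of $(A_x,F_{0x},\phi,D_t\phi)$ at one time, subject to the Gauss law $\pt^jF_{j0}=J_0$. We call it \emph{localized} if it is smooth and, outside some ball,
\[
\phi=D_t\phi=0,\qquad F_{jk}=0,\qquad F_{0j}=q\,x_j/|x|^4\quad(q\in\R).
\]
After a translation, the data are given at $t=t_0$ and the ball is $\{|x|\le t_0-1\}$.

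Massive waves are naturally described on the hyperboloids $H_\tau=\{t^2-|x|^2=\tau^2,\ t>0\}$. Write $(t,x)=\tau y$ with $y\in\mathbb H^4$. Let $\sD$ be the part of $D$ tangent to $H_\tau$, let $E=F(\pt_\tau,\cdot)$ and $B=F|_{H_\tau}$, and let $\|\cdot\|$ be the norm of $L^2(H_\tau)$ for the induced metric.

\begin{theorem}[Large data decay and scattering]\label{main}
For every localized data set the following statements hold.
\begin{enumerate}
\item There is a global smooth solution of \eqref{MKG}, unique up to gauge, and $\phi\in L^3\cap L^4(\R^{4+1})$.
\item For every $\eta>0$ and all $T\ge t_0$,
\[
\frac1T\int_T^{2T}\|\sD\phi\|^2\,d\tau\ls T^{-1},\qquad
\frac1T\int_T^{2T}\big(\|E\|^2+\|B\|^2\big)\,d\tau\ls_\eta T^{-1+\eta}.
\]
\item In the Coulomb gauge of the foliation $H_\tau$ there are $b^\infty_\pm\in L^2(\mathbb H^4)$ such that, with $\phi^\infty=\tau^{-2}\big(e^{i\tau}b^\infty_+(y)+e^{-i\tau}b^\infty_-(y)\big)$,
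\[
\|\phi-\phi^\infty\|+\|D_\tau\phi-\pt_\tau\phi^\infty\|+\|\sD\phi\|+\|E\|+\|B\|\to0\qquad(\tau\to\infty).
\]
\end{enumerate}
The same holds towards the past.
\end{theorem}

No smallness or symmetry is assumed. The function $\phi^\infty$ has the stationary phase form of a free Klein-Gordon wave, with no phase correction. For a free Maxwell field, $\|E\|^2+\|B\|^2$ decays no faster than $\tau^{-1}$.

The theorem has three limitations. It does not cover all data of finite energy. Its constants depend on the solution and not only on the energy. Convergence is proved on hyperboloids, not on the slices $t=\text{const}$.

\subsection{Previous work}
For the massless equation, small critical data were treated by Rodnianski-Tao \cite{RT} in high dimensions and by Krieger-Sterbenz-Tataru \cite{KST} on $\R^{4+1}$. Oh-Tataru \cite{OT1,OT2,OT3} and Krieger-L\"uhrmann \cite{KL} then proved global well-posedness and scattering for large energy. Gavrus \cite{G} obtained the small data theorem with positive mass and pointed out that its large data version is open. Theorem \ref{main} answers this question for localized data, in the sense just described. We use the estimates of \cite{G}, but not the massless large data theorem.

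On $\R^{3+1}$, the asymptotics of large massless solutions are known \cite{YY}. With mass, the decay results of Psarelli \cite{Ps}, Klainerman-Wang-Yang \cite{KWY}, Fang-Wang-Yang \cite{FWY} and Chen \cite{Ch} require a small scalar field.

The nonrelativistic limit of MKG is a Schr\"odinger-Poisson system for particles and antiparticles \cite{BMS,MN}. In four space dimensions it is mass critical. Scattering for one species was recently proved by Ma-Miao-Rosenzweig-Zheng \cite{MMRZ}, by the method of Dodson \cite{Do}. We need two species, which attract each other, and we give a separate proof. A mass critical limit plays the same role for power nonlinearities in \cite{KSV,CGM}.

\subsection{Main ideas}

\subsubsection*{The rest mass}
As in the monotonicity formula of \cite{OT3}, the energy on $H_\tau$ decreases. The loss is proportional to the kinetic and field energy $K$, which gives $\int K\,d\tau/\tau<\infty$. It gives no rate, because the energy also contains the rest mass. The rest mass does not decay, and annihilation can turn it into radiation. We must show that the amount converted while $\tau$ doubles is much smaller than $K$.

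\subsubsection*{An auxiliary field}
The particle number is not a local quantity. We introduce a field $w$ which solves a damped covariant Klein-Gordon equation and is close to $D_\tau^{-1}\phi$. From $\phi$ and $w$ we build a local gauge invariant substitute for energy minus rest mass. The only dangerous term in its derivative is the work of $E$ on $J[w]-J[\phi]$.

\subsubsection*{Small Lorentz frames}
Suppose $K\approx\ka^2$. In a box of size $\ka\tau$, viewed in its rest frame, the matter has velocity $O(\ka)$. The work done there is $O(\ka^{3+c})$, because two massive waves never resonate with a photon. About $\ka^{-1}$ successive boxes double $\tau$, so the total error is $O(K^{1+c/2})$.

\subsubsection*{Two critical problems}
The mass in a box need not be small, and this is where the Schr\"odinger-Poisson system enters. Comparing with it loses a logarithm of $\tau$, which is paid for by $\int K\,d\tau/\tau<\infty$. To exclude blow-up in finite time, we show that concentrating energy is null and then make it small by a Lorentz boost. Boosts have been used to lower the energy before, for example in \cite{KNS}.

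\section{Preliminaries}

\subsection{Notation}
We write $\Box=-\pt_t^2+\Delta$, $\Box_A=D^\alpha D_\alpha$, $\pt=(\pt_t,\nabla)$, $z[t]=(z,\pt_tz)(t)$ and $L^qL^r=L^q_tL^r_x$. The Leray projection is $\cP$. The Littlewood-Paley projections are $P_k$ for $k\in\mathbb Z$ and, in the inhomogeneous version, $\bar P_k$ for $k\ge0$. The symbol $O_X(\ep)$ stands for a term of norm $\ls\ep$ in $X$, and $c>0$ for a small absolute constant. Kato's inequality $|\nabla|z||\le|D_xz|$ is used without comment.

\subsection{Smooth solutions}
A smooth data set is \emph{regular} if $\phi$ and $D_t\phi$ have compact support and $F\in H^\infty$. By the classical theory in the gauge $A_0=0$, such data have a local smooth solution. It remains regular and is unique in domains of dependence. It can be put in the Coulomb gauge $\dv A_x=0$, where
\begin{equation}\label{CG}
\Box A_x=\cP J_x,\qquad\Delta A_0=J_0,\qquad\Delta\pt_tA_0=\dv J_x.
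\end{equation}
The next lemma is a simple form of the gluing in \cite{OT1}.

\begin{lemma}\label{ext}
Consider smooth data on a closed ball of radius $L$, and let $|\cdot|_2$ be the $L^2$ norm on the ball. Suppose $\epsilon:=|F|_2+|D_x\phi|_2+L^{-1}|\phi|_2\le1$ and $|D_t\phi|_2\ls1$. After a gauge transformation the data extend to regular Coulomb data with
\begin{gather*}
\|A_x[0]\|_{\dot H^1\times L^2}+\|\nabla A_0\|_2\ls\epsilon,\\
\|\nabla(A_x,\phi)[0]\|_{\dot H^1\times L^2}\ls|\nabla F|_2+|D_xD\phi|_2+L^{-1}.
\end{gather*}
Both $\phi$ and $D_t\phi$ are extended by a linear map $h\mapsto\tilde h$ with $\|\tilde h\|_2\ls|h|_2$ and $\|\nabla\tilde h\|_2\ls|D_xh|_2+L^{-1}|h|_2$.
\end{lemma}

\begin{proof}
Scale to $L=1$. The regularized Poincar\'e operator \cite{CM} inverts $d$ on closed forms and maps $H^k$ to $H^{k+1}$ on the ball. So we may assume $\|A_x\|_{H^{k+1}}\ls\|F\|_{H^k}$. Extend $A_x,\phi,D_t\phi$ by Stein's operator followed by a cutoff, and put $e=-\nabla\Delta^{-1}J_0$ for the extended fields. On the ball $F_{0x}-e$ is divergence free, so it is the divergence of a two-form with one more derivative. Extend this form, take its divergence and add $e$. Finally pass to the Coulomb gauge. The bounds follow from Sobolev's inequality together with $\|e\|_2\ls\|\phi\|_4\|D_t\phi\|_2$, $\|\nabla e\|_2\ls\|\phi\|_4\|D_t\phi\|_4$ and $\|h\|_8^2\ls\|h\|_4\|\nabla|h|\|_4$.
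\end{proof}

\subsection{Hyperboloids}
Consider a global smooth solution with localized data, and let $\tau\ge t_0$. Then $\phi$ and $B$ have compact support in $H_\tau$, and $E\in L^2$. Here and in Section \ref{sec:main}, $\jb{\cdot,\cdot}$ is the real inner product of $L^2(H_\tau)$, and $\nabla$ and $\|\cdot\|_p$ refer to $H_\tau$. Set
\[
\dot z=(D_\tau+2/\tau)z,\qquad\cL=\sD^*\sD-2\tau^{-2}.
\]
Then $-\Box_Az=\ddot z+\cL z$ and $\jb{z_1,z_2}'=\jb{\dot z_1,z_2}+\jb{z_1,\dot z_2}$, where $'=d/d\tau$. The spectrum of $\mathbb H^4$ begins at $9/4$, so
\[
\|z\|_4^2+\tau^{-2}\|z\|^2\ls\|\sD z\|^2\simeq\jb{\cL z,z}.
\]

On coclosed one-forms the spectrum begins at $1/4$ \cite{Don}. Hence $B=da$ for a unique coclosed $a\in L^2$. Let $E=E_T+E_L$ be the decomposition into coclosed and exact parts, and write $E_L=-dA_\tau$ with $A_\tau\in H^1$. Then $\pt_\tau a=E_T$, so $A_\tau d\tau+a$ is a potential for $F$. This is the \emph{Coulomb gauge of the foliation}. In it,
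\begin{equation}\label{gap}
\|a\|\le2\tau\|B\|,\qquad\|a\|_4\ls\|B\|,\qquad\|A_\tau\|_4\ls\|E_L\|.
\end{equation}
Maxwell's equations read $\pt_\tau B=dE$ and $\tau^{-2}\pt_\tau(\tau^2E)=-d^*B-J[\phi]$. Together with $[D_\tau,\sD]=iE$ they give
\begin{align}
\tfrac12\jb{\cL z,z}'&=\jb{\cL z,\dot z}-\tau^{-1}\jb{\cL z,z}+\jb{E,J[z]},\label{id1}\\
\tfrac12(\|E\|^2+\|B\|^2)'&=-\tau^{-1}\|E\|^2-\jb{E,J[\phi]},\label{id2}\\
\jb{a,E}'&=\|E_T\|^2-\|B\|^2-\jb{a,J[\phi]}.\label{id3}
\end{align}
In particular the energy $\mathcal H=\frac12(\|\dot\phi\|^2+\|\phi\|^2+\jb{\cL\phi,\phi}+\|E\|^2+\|B\|^2)$ satisfies
\begin{equation}\label{mono}
\tau\mathcal H'=-\jb{\cL\phi,\phi}-\|E\|^2.
\end{equation}
So $\mathcal H\ls1$, and by \eqref{gap} we have $\|\sD z\|\simeq\|\nabla z\|$.

Let $R=(1-\Delta_{H_\tau})^{-1}$, and define
\[
Y[z]=\jb{(1-R)z,z}=\|\nabla Rz\|^2+\|(1-R)z\|^2,\qquad K=\|\sD\phi\|^2+\|E\|^2+\|B\|^2+Y[\dot\phi].
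\]
We have $R'=\frac2\tau R(1-R)$ and $\|[A_\tau,R]z\|\ls\|A_\tau\|_4\|z\|_4$. Hence, if $\ddot z+z+\cL z=f$,
\begin{equation}\label{vir}
Y[\dot z]\le\jb{\dot z,(1-R)z}'+C\|\sD z\|\big(\|\sD z\|+\|f\|+(\|E_L\|+\tau^{-1})\|\dot z\|\big).
\end{equation}

\begin{lemma}\label{mor}
We have $K\ls1$ and $\int^\infty K\,d\tau/\tau<\infty$.
\end{lemma}

\begin{proof}
For $\sD\phi$ and $E$ use \eqref{mono}. For $B$, integrate \eqref{id3} against $\tau^{-1}$, using $|\jb{a,E}|\le2\tau\|B\|\|E\|$ and $|\jb{a,J}|\ls\|B\|\|\sD\phi\|^2$. For $Y[\dot\phi]$, integrate \eqref{vir} against $\tau^{-1}$.
\end{proof}

\section{Function spaces}

We denote by $S,\bS,N,\bar N$ the spaces $S^1,\bar S^1,N^0,\bar N^0$ of \cite[Section 3]{G} for $d=4$, and set $\cN=\bar N\cap L^2H^{-1/2}$. Barred spaces are adapted to $\Box-1$ and unbarred ones to $\Box$. The \emph{modulation} is the distance, in the time frequency, to the corresponding characteristic set. The dyadic pieces of $N$ are normed by $L^1L^2+X_1^{-1/2}$, whose dual is $N^*=L^\infty L^2\cap X_\infty^{1/2}$, and similarly for $\bar N$. On time intervals we use restriction norms. Sharp time cutoffs are bounded on $N$ and $\bar N$ (see \cite[Proposition 3.3]{OT2}, \cite[Section 7.7]{G}). We need only the following results from \cite{G}.

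\subsection{Embeddings}
Both $S$ and $\bS$ control, with square summable dyadic pieces, the energy, the $X^{1/2}_\infty$ norm of the gradient and the $\dot H^1$ wave Strichartz norms. For $\bS$ the gradient is replaced by $(\jb\nabla,\pt_t)$. In particular both spaces embed in $L^2L^8$ and in
\[
\mathcal Z:=L^3\dot B^{1/3}_{4,3}\subset L^3L^6.
\]
Moreover $\bS\subset L^2L^{4,2}$, and at bounded frequencies $\pt_tz$ obeys the same Strichartz bounds as $z$. For cubes $Q$ of side $2^{k'}\ls2^k$,
\begin{equation}\label{box}
\Big(\sum_Q\|P_Q\bar P_kz\|_{L^2L^\infty}^2\Big)^{1/2}\ls2^{k'-k/2}\|\bar P_kz\|_{\bS},
\end{equation}
and the same holds for $P_kA$ in $S$ \cite[Section 9.2]{G}.

\subsection{Linear estimates}
Let $\Af$ be the free wave with divergence free data $A_x[0]$, small in $\dot H^1\times L^2$. With $C$ large, put $\pi[A]z=\sum_{k\ge0}P_{<k-C}A\cdot\nabla\bar P_kz$ and $\Box^p=\Box-1+2i\pi[\Af]$. By \cite[Section 4.2 and Theorem 5.1]{G},
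\begin{equation}\label{lin}
\|A\|_S\ls\|A[0]\|_{\dot H^1\times L^2}+\|\Box A\|_{N\cap L^2\dot H^{-1/2}},\qquad
\|z\|_{\bS}\ls\|z[0]\|_{H^1\times L^2}+\|\Box^pz\|_{\cN}.
\end{equation}

\subsection{Multilinear estimates}
Let $\bA_x(z_1,z_2)=\Box^{-1}\cP\Im(\bar z_1\nabla z_2)$, with zero data, and let $\bA_0(z_1,z_2)=\Delta^{-1}\Im(\bar z_1\pt_tz_2)$. For divergence free $A$, \cite[Section 6]{G} gives
\begin{align}
\|A\cdot\nabla z-\pi[A]z\|_{\bar N}&\ls\|A\|_S\|z\|_{\bS},\label{G1}\\
\|A\cdot\nabla z\|_{\bar N}&\ls\|A[0]\|_{\ell^1(\dot H^1\times L^2)}\|z\|_{\bS}\qquad\text{if }\Box A=0,\label{G2}\\
\|\bA^\alpha(z_1,z_2)\pt_\alpha z\|_{\bar N}&\ls\|z_1\|_{\bS}\|z_2\|_{\bS}\|z\|_{\bS}.\label{G3}
\end{align}
Here $\ell^1$ means summation over dyadic frequencies. By \cite[Section 9.3]{G},
\begin{equation}\label{G4}
\|P_{k_0}\cP(\bar P_{k_1}z_1\nabla\bar P_{k_2}z_2)\|_N\ls2^{(k_{\min}-k_{\max})/2}\|\bar P_{k_1}z_1\|_{\bS}\|\bar P_{k_2}z_2\|_{\bS}.
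\end{equation}
The part in which all three modulations are below $2^{k_{\min}-m}$ gains a further factor $2^{-m/4}$. This is \cite[Proposition 8.13]{G} combined with the box norms of \cite[Section 9.2]{G}.

\subsection{Small data}\label{small}
Regular Coulomb data for which $(A_x,\phi)[0]$ is small in $(\dot H^1\times L^2)\times(H^1\times L^2)$ have a global smooth solution. The norm of this solution with one more derivative is bounded, for all time, by an absolute constant times its initial value \cite[Theorem 7.1 and Section 7.5]{G}.

\section{Statements of the main estimates}

\begin{proposition}\label{reg}
Every regular data set has a global smooth solution.
\end{proposition}

For $u:\R^4\to\mathbb C^2$ put $\bq=\operatorname{diag}(1,-1)$, $V[u]=(-\Delta)^{-1}(|u_1|^2-|u_2|^2)$ and $\cV(u)=V[u]\bq u$. By the Hardy-Littlewood-Sobolev inequality, $\cV$ is a bounded trilinear map from $L^3_{t,x}$ to $L^1L^2$. Fix a smooth, radial, uniformly convex $\omega(\xi)$ which equals $\jb\xi-1$ for $|\xi|\le20$ and $|\xi|^2/2+\text{const}$ for large $\xi$. The flow $e^{-it\omega}$ has dispersive decay $|t|^{-2}$. It therefore obeys the Schr\"odinger Strichartz estimates, including the one in $L^2L^{4,2}$ \cite{KT}.

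\begin{proposition}\label{SP}
For every $M$ there are $\ep>0$ and $C(M)$ with the following property. Suppose $u\in L^3([0,T]\times\R^4)$ satisfies
\[
u=e^{-it\omega}u_0-i\int_0^te^{-i(t-t')\omega}\cV(u)\,dt'+e,\qquad\|u_0\|_2\le M,\quad\|\nabla u_0\|_2+\|e\|_{L^3_{t,x}}\le\ep.
\]
Then $\|u\|_{L^3_{t,x}}\le C(M)$.
\end{proposition}

Let $\Pi$ be a smooth radial multiplier equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. The slow and fast parts of $\phi$ are $\phi_s=\Pi\phi$ and $\phi_f=\phi-\phi_s$. In the next two statements $M\ge1$ is given, $\ka$ is small depending on $M$, and
\[
\ka^{-1}\le L\le\exp(\ka^{-3}),\qquad0<\delta\le1.
\]
We consider a Coulomb solution with regular data such that
\begin{equation}\label{hyp}
\|A_x[0]\|_{\dot H^1\times L^2}\le M\ka,\quad\|\phi[0]\|_{H^1\times L^2}\le M\delta,\quad\|\nabla\jb\nabla^{-1}\phi[0]\|_{H^1\times L^2}\le M\delta\ka.
\end{equation}

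\begin{proposition}\label{slow}
On the time interval $[0,20L]$,
\begin{equation}\label{slowb}
\|A_x\|_S\ls_M\ka,\qquad\|\phi\|_{\bS}\ls_M\delta,\qquad\|\nabla\phi_s\|_{\bS}+\|\phi_f\|_{\bS}\ls_M\delta\ka.
\end{equation}
\end{proposition}

\begin{proposition}\label{tri}
Let $w$ be a smooth solution, in $\{0\le t\le20L,\ |x|\le100L-t\}$, of
\[
(\Box_A-1)w=\mathsf d\,(n^\mu D_\mu w+hw-\phi),
\]
where the coefficients are smooth and $|\mathsf d|+L|\nabla\mathsf d|\le M/L$, $|n^j|\le M\ka$, $|n^0-1|+|h|\le M\ka^2$. Let $\chi$ be a smooth vector field supported in $\{5L\le t\le15L,\ |x|\le5L\}$, with $|\pt^k\chi^0|+\ka^{-1}|\pt^k\chi^j|\le ML^{-k}$ for $k\le2$. Put
\[
\rho^2=\frac1L\int_L^{2L}\int_{|x|\le50L}|D_tw-\phi|^2+L^{-2}|w+D_t\phi|^2\,dx\,dt.
\]
Then
\begin{equation}\label{trib}
\Big|\iint\chi^\mu F_{\mu\nu}\big(J^\nu[w]-J^\nu[\phi]\big)\,dx\,dt\Big|\ls_M\delta^2\ka^{3+c}+\ka^{1/2}\rho^2.
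\end{equation}
\end{proposition}

Propositions \ref{slow} and \ref{tri} are proved in Sections \ref{sec:bil}--\ref{sec:tri}. Propositions \ref{SP} and \ref{reg} do not depend on them and are proved in Sections \ref{sec:SP} and \ref{sec:reg}.

\section{Proof of the main theorem}\label{sec:main}

The solution is global by Proposition \ref{reg}. Fix $\beta<1$ close to $1$ and a large number $m$. Constants may depend on $\beta$ and on the solution, and $o(1)$ refers to $m\to\infty$. For $\tau_0\in[e^m,e^{2m}]$ define
\[
g=m^{-9/10}(\tau/\tau_0)^{-\beta},\qquad L=\tau g^{1/2},\qquad\sigma=\int_{\tau_0}^\tau\frac{d\tau}L.
\]
For $\sigma\ge-20$ we have $L^{-2}=o(g)$ and $g^{3/2}\log L\le1$. Over $O(\log m)$ units of $\sigma$, the quantities $\tau,g,L$ change by a factor $1+o(1)$. Let $j_0=\lceil10\log m\rceil+50$. By Lemma \ref{mor} and the pigeonhole principle we can choose $\tau_0$ so that
\begin{equation}\label{start}
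\int_{-20}^{j_0+5}K\,d\sigma\ls\frac{\log m}m=o(g(\tau_0)).
\end{equation}

\subsection{The auxiliary field}
Let $\vartheta$ be smooth and increasing, with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$, and let $\mathsf d=\vartheta(\sigma)/L$. Define $w$ by the linear equation
\[
(\Box_A-1)w=\mathsf d\,(\dot w-\phi),\qquad w=0\ \text{ for }\tau\le\tau_0.
\]
It is smooth and supported in $|x|\le t-1$. The functions $r=\dot w-\phi$ and $s=\dot\phi+w$ satisfy
\[
\dot r=-s-\cL w-\mathsf dr,\qquad\dot s=r-\cL\phi.
\]
Set
\begin{gather*}
G_0=\tfrac14\big(\|r\|^2+\|s\|^2+\jb{\cL\phi,\phi}+\jb{\cL w,w}\big),\qquad G=G_0+\tfrac12(\|E\|^2+\|B\|^2),\\
W=\jb{s,\phi}-\jb{r,w},\qquad X=\tfrac12\jb{E,J[w]-J[\phi]}.
\end{gather*}
Since $\dot\phi=s-w$, we have $K\ls G$, $\|w\|\ls1+G_0^{1/2}$ and $|W|\ls G_0^{1/2}+G_0$. From \eqref{id1} and \eqref{id2}, and by differentiating $W$,
\begin{align}
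G'&=-\tfrac1{2\tau}\big(\jb{\cL\phi,\phi}+\jb{\cL w,w}+2\|E\|^2\big)-\tfrac{\mathsf d}2\|r\|^2+X,\label{dG}\\
G-\tfrac14W'&=\tfrac12\big(\|r\|^2+\jb{\cL\phi,\phi}+\|E\|^2+\|B\|^2\big)-\tfrac{\mathsf d}4\jb{r,w}.\label{dW}
\end{align}

\subsection{Summation over Lorentz frames}
Let $I_j=[j,j+2]$ and $I_j^-=[j-10,j-4]$, as intervals of $\sigma$. Note that $I_j^-$ lies in the past of $I_j$.

\begin{lemma}\label{sum}
Suppose $j\ge-5$ and $\int_{I_j^-}K\,d\sigma\le g$, with $g$ evaluated at $\sigma=j$. If $\chi(\sigma)$ is smooth, supported in $I_j$ and bounded in $C^2$, then
\[
\Big|\int\chi X\,d\tau\Big|\ls g^{3/2+c}+g^{1/4}\int_{I_j^-}(\|r\|^2+gG)\,d\sigma,\qquad\int_{I_j}\|\phi\|_4^4\,d\sigma\ls g^2.
\]
\end{lemma}

\begin{proof}
Let $\tau_*$, $L$ and $\ka=g^{1/2}=L/\tau_*$ be the values at $\sigma=j-10$. Take a partition of unity $\psi_i(y)$ on $\mathbb H^4$, adapted to boundedly overlapping balls of radius $\ka$. For each $i$ use the Lorentz frame in which the centre of the ball is $(1,0)$. The sets
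\[
Q_i=\{L\le t-\tau_*\le4L,\ |x|\le100L\}
\]
have bounded overlap and lie in $\{\sigma\in I_j^-\}$. Within distance $O(L)$ of $Q_i$, the field $n=\pt_\tau$ satisfies $n^j=O(\ka)$ and $n^0=1+O(\ka^2)$, and $\tau^{-1}\ls\ka^2$. Hence the Cartesian components of $F$ are $O(|E|+|B|)$, and
\begin{equation}\label{frame}
|D_xz|\ls|\sD z|+\ka(|\dot z|+|z|),\qquad|D_tz-\dot z|\ls\ka|\sD z|+\ka^2(|\dot z|+|z|).
\end{equation}

Let $p=R\dot\phi$. Then $\|\sD p\|^2+\|\dot\phi-p\|^2\ls K$, and the equation for $\phi$ gives $\|\dot p\|\ls1$. Define $\delta_i^2$ as a small constant times
\[
\frac1L\int_{Q_i}|\phi|^2+|\dot\phi|^2+|\dot p|^2+\ka^{-2}\big(|\sD\phi|^2+|E|^2+|B|^2+|\sD p|^2+|\dot\phi-p|^2\big),
\]
so that $\sum\delta_i^2\le1$. Choose a time $t_i\in[\tau_*+L,\tau_*+2L]$ at which the spatial integral of this density is $\ls\delta_i^2$, and apply Lemma \ref{ext} to the ball $|x|\le100L$. For the extension,
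\[
\pt_t\phi=\tilde p+(D_t\phi-p)^\sim-iA_0\phi.
\]
The first term has gradient $O_{L^2}(\delta_i\ka)$ and the other two are $O_{L^2}(\delta_i\ka)$, by \eqref{frame}. Thus \eqref{hyp} holds at time $t_i$ with $\delta=\delta_i$ and $M\ls1$.

The extended solution agrees with ours, up to gauge, in the domain of dependence of the ball. Proposition \ref{tri} applies with $h=2/\tau$ and $\chi^\mu=\chi\psi_in^\mu$. By \eqref{frame},
\[
\sum_i\rho_i^2\ls\int_{I_j^-}\big(\|r\|^2+\ka^2G+\ka^4\big)\,d\sigma.
\]
Summing \eqref{trib} gives the first bound. The second follows from $\|\phi\|_{L^\infty L^4}\ls\delta_i\ka$, which is part of \eqref{slowb}.
\end{proof}

We may assume $c\le1/4$ in the lemma, and we take $\beta$ with $\beta(1+c)>1$.

\subsection{Decay}
A \emph{cutoff at $j$} is a smooth function of $\sigma$ that rises from $0$ to $1$ on a specified unit interval, equals $1$ up to $j-1$, and decreases to $0$ at $j+2$, with derivative at most $-c$ on $[j,j+1]$. When we integrate $X$ against it, we split the integral into pieces supported in $I_i$, $i\le j$, and use Lemma \ref{sum}. This requires information only for $\sigma\le j-4$.

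\step1 \emph{Relaxation of $w$.} For $j\le j_0$ the hypothesis of Lemma \ref{sum} follows from \eqref{start}. We have $G\ls1$ for $\sigma\le0$. Integrating $G'\le X$ against cutoffs rising on $[-2,-1]$ gives, inductively, $\int_j^{j+1}G\,d\sigma\ls1$ for $j\le25$.

For $\sigma\ge1$ let $\cG_1=G-W/(8L)+C_0L^{-2}$, which is comparable to $G+L^{-2}$ if $C_0$ is large. By \eqref{dG} and \eqref{dW},
\[
\pt_\sigma\cG_1\le-\tfrac14\cG_1-\tfrac14\|r\|^2+C(K+L^{-2})+LX.
\]
Integrate against $e^{\sigma/8}$ times a cutoff rising on $[20,21]$. The errors $g^{1/4}(\|r\|^2+gG)$ are absorbed by the negative terms for $\sigma\ge21$, and contribute $O(1)$ before that. Hence
\[
\int_j^{j+1}G\,d\sigma\ls e^{-j/8}+\frac{\log m}m+g^{3/2}+L^{-2}\qquad(25\le j\le j_0).
\]
This is $o(g)$ for $j_0-20\le j\le j_0$.

\step2 \emph{Propagation.} Define
\[
\cE=G+\tau^{-1}\big(\tfrac12\jb{a,E}-\tfrac14W\big)+C_0\tau^{-2}.
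\]
By \eqref{gap},
\begin{equation}\label{coer}
\tfrac12G_0+\tfrac12(\|E\|-\|B\|)^2\le\cE\ls G+\tau^{-2}.
\end{equation}
Since $K\ls1$, we have $|\jb{a,J[\phi]}|\ls K^{3/4}\|\phi\|_4\ls g^{1/4}G+g^{-3/4}\|\phi\|_4^4$. Adding $\tau$ times \eqref{dG}, then \eqref{dW}, and half of \eqref{id3}, we obtain
\begin{equation}\label{dE}
(\tau\cE)'\le-\frac\tau{4L}\|r\|^2-\tfrac12\jb{\cL w,w}-\tfrac12\|E_L\|^2+\tau X+C\,\mathrm{err},
\end{equation}
where $\mathrm{err}=g^{1/4}G+g^{-3/4}\|\phi\|_4^4+L^{-2}$.

Fix $\beta<\beta_1<\beta_2<1$. By \eqref{coer}, $\|E\|^2\ge\beta_2G-C\cE$, so \eqref{dG} gives $\tau G'\le-\beta_2G+C\cE+\tau X$. For a small fixed $\epsilon>0$, the function $\cG_2=\cE+\epsilon G$ therefore satisfies
\[
\cG_2'\le-\frac{\beta_2}\tau\cG_2-\frac1{4L}\|r\|^2+(1+\epsilon)X+\frac C\tau\,\mathrm{err}.
\]
We claim that
\begin{equation}\label{dec}
\int_j^{j+1}G\,d\sigma=o(g)\qquad\text{uniformly for }j\ge j_0-20.
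\end{equation}
Let $j>j_0$, and suppose that the earlier integrals are at most a small fixed multiple of $g$. Since $K\ls G$, Lemma \ref{sum} is then available up to $I_j$. Integrate the last differential inequality against $\tau^{\beta_1}$ times a cutoff at $j$ rising on $[j_0-5,j_0-4]$.

As $d\sigma=g^{-1/2}d\tau/\tau$, the term $X$ produces errors with density
\[
\tau^{\beta_1}\big(g^{1+c}/\tau+g^{1/4}\|r\|^2/L+g^{3/4}G/\tau\big)
\]
with respect to $d\tau$. The last two are absorbed where the cutoff equals $1$, and Step 1 controls them before that. The term $g^{1/4}G$ in $\mathrm{err}$ is absorbed pointwise. What remains is
\[
\tau^{\beta_1}\int_j^{j+1}G\,d\sigma\ls o\big(\tau_0^{\beta_1}g(\tau_0)\big)+\int_{\tau_0}^{2\tau}\tau_1^{\beta_1-1}\big(g^{1+c}+L^{-2}\big)\,d\tau_1=o(\tau^{\beta_1}g).
\]
This closes the induction. Since $\beta$ is arbitrarily close to $1$, \eqref{dec} proves the bound for $E$ and $B$ in Theorem \ref{main}.

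\step3 \emph{The endpoint for the scalar field.} From now on $m$ is fixed. By \eqref{dec} and Lemma \ref{sum}, both $\mathrm{err}$ and $g^{1+c}$ are integrable in $\tau$. Integrating \eqref{dE} against the same cutoffs and using \eqref{coer} gives
\begin{equation}\label{end}
\int_T^{2T}G_0\,d\tau\ls1,\qquad\int^\infty\big(\|r\|^2+\|\sD w\|^2+\|E_L\|^2\big)\,d\tau<\infty.
\end{equation}
This completes part (2).

Next integrate \eqref{vir} with $z=w$ up to a sequence of times at which $G\le1$. Since $\phi=\dot w-r$, \eqref{end} yields $\int^\infty Y[\phi]\,d\tau<\infty$. Now
\[
\|\phi\|_3^3\ls\|R\phi\|\|\nabla R\phi\|^2+\|(1-R)\phi\|\|\phi\|_4^2\ls Y[\phi]+\|\phi\|_4^4,
\]
and $\|\phi\|_4^4$ is integrable by Lemma \ref{sum}. The part of $\{t\ge t_0,\ |x|\le t-1\}$ below any $H_\tau$ is compact. Together with time reversal this proves part (1).

\subsection{Proof of scattering}
We adapt an argument of Tsutsumi and Yajima \cite{TY}. The functions $b_\pm=\frac12e^{\mp i\tau}\tau^2(\phi\mp i\dot\phi)$ are bounded in $L^2(\mathbb H^4)$, whose real inner product we denote by $(\cdot,\cdot)$. They satisfy $D_\tau b_\pm=\pm\frac i2e^{\mp i\tau}\tau^2\cL\phi$. So for $\varphi\in H^1(\mathbb H^4)$,
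\[
|(b_\pm,\varphi)'|\ls\tau^{-1}(\|\sD\phi\|+\|E_L\|)\|\nabla_y\varphi\|_{L^2(\mathbb H^4)}.
\]
By \eqref{end}, $b_\pm$ has a weak limit $b_\pm^\infty$, and
\begin{equation}\label{weak}
|(b_\pm(T)-b_\pm^\infty,\varphi)|\ls T^{-1/2}\|\nabla_y\varphi\|_{L^2(\mathbb H^4)}.
\end{equation}

Choose a sequence $T\to\infty$ along which $T(Y[\phi]+\|\sD w\|^2)+G\to0$, and take $\varphi=\frac12e^{\mp iT}T^2(R\phi\pm iw)(T)$. Then the right side of \eqref{weak} tends to zero, and so does $b_\pm(T)-\varphi$ in $L^2$. Hence $b_\pm(T)\to b_\pm^\infty$ strongly along the sequence. The monotone quantity
\[
\mathcal H=\|b_+\|_{L^2}^2+\|b_-\|_{L^2}^2+\tfrac12\big(\jb{\cL\phi,\phi}+\|E\|^2+\|B\|^2\big)
\]
therefore tends to $\|b^\infty_+\|_{L^2}^2+\|b^\infty_-\|_{L^2}^2$. By weak lower semicontinuity, $b_\pm\to b^\infty_\pm$ strongly as $\tau\to\infty$, and the last bracket tends to zero. This is part (3). \qed

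\section{Core bilinear forms}\label{sec:bil}

Call a function \emph{low} if its spatial Fourier support lies in a fixed ball. If $|\xi|\ls1$, then for all signs
\begin{equation}\label{nonres}
\big||\eta|\pm\jb{\xi+\eta}\pm\jb\xi\big|\gtrsim\min(|\eta|,1).
\end{equation}
So when a wave of frequency $2^k$ meets two Klein-Gordon waves, one of them low, at least one of the three has modulation $\gtrsim\min(2^k,1)$. In this section we call such a modulation large.

\begin{lemma}\label{bil}
Let $u$ be low and $\|u\|_{\bS},\|z\|_{\bS}\le1$.
\begin{enumerate}
\item $\|P_k(uz)\|_N\ls2^{-|k|/2}$.
\item If $\Box A=0$, then $\|uP_kA\|_{\bar N}\ls\min(1,2^{-k/2})\|P_kA[0]\|_{\dot H^1\times L^2}$.
\item If $z$ is low and vector valued, then $\|\Box^{-1}\cP(uz)\cdot\nabla z'\|_{\bar N}\ls\|z'\|_{\bS}$ for all $z'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $k\le C$, and decompose both inputs into cubes of side $2^k$. By \eqref{box}, $\|P_k(uz)\|_{L^2L^2}\ls2^k$. This suffices when the output has large modulation. If an input has large modulation, it is $O_{L^2L^2}(2^{-k/2})$, and \eqref{box} for the other input gives $O_{L^1L^2}(2^{k/2})$.

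Suppose $k>C$. If the output or $z$ has large modulation, put $u$ in $L^2L^\infty$ to get $2^{-k}$. If $u$ has large modulation, use \eqref{box} for $z$ with unit cubes to get $2^{-k/2}$.

(2) Now only the output or $u$ can have large modulation. For $k\le C$ use $\|P_kA\|_{L^2L^\infty}\ls2^{k/2}\|P_kA\|_S$ in both cases. For $k>C$ argue as in (1).

(3) Let $Q$ be a smooth spacetime multiplier, homogeneous of degree zero, which equals $1$ near the light cone and is supported in a thin conic neighbourhood of it. Put $A'=(1-Q)\Box^{-1}\cP(uz)$, where for the moment $\Box^{-1}$ is a Fourier multiplier. The kernel of $(1-Q)\Box^{-1}$ is $O(|(t,x)|^{-3})$. If $U\subset\R^4$ has measure $\varrho^4$, then
\[
\int\sup_x\int_U(|t|+|x-x'|)^{-3}\,dx'\,dt\ls\int\min(\varrho,\varrho^4|t|^{-3})\,dt\ls|U|^{1/2}.
\]
So this operator maps $L^1L^{2,1}$ to $L^1L^\infty$, as in \cite[Section 4.1]{G}. Since $u,z\in L^2L^{4,2}$, we get $\|A'\|_{L^1L^\infty}\ls1$.

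Cauchy-Schwarz in the time frequency gives $\|\pt P_kA'\|_{L^\infty L^2}\ls2^{-k/2}\|P_k(uz)\|_{L^2L^2}\ls2^{k/2}$. In $QP_k(uz)$ one input has large modulation, so this term is $O_{L^1L^2}(2^{k/2})$. By Duhamel's formula, the solution with zero data differs from $A'$ by an integrable superposition of free waves with $\ell^1$ data, truncated in time. Now apply \eqref{G2}.
\end{proof}

\begin{lemma}\label{gain}
Let $0<\theta<1$. Suppose $\|\pt H\|_{N^*},\|z_1\|_{\bS},\|z_2\|_{\bS}\le1$, and suppose that $\Box H$, $(\Box-1)z_1$ and $(\Box-1)z_2$ are $O_{L^2H^{-1/2}}(\theta)$. Then
\[
\Big|\iint\pt H\cdot\cP(z_1\nabla z_2)\Big|\ls\theta^c,\qquad\text{and}\qquad\Big|\iint\pt H\,z_1z_2\Big|\ls\theta^c\quad\text{if $z_2$ is low}.
\]
\end{lemma}

\begin{proof}
Decompose dyadically and let $m\ge1$. By \eqref{G4} or Lemma \ref{bil}(1), the terms with $k_{\max}-k_{\min}>m$ contribute $O(2^{-m/2})$. Consider the other terms, with $k=k_{\max}\ge0$. The part in which all modulations are below $2^{k-2m-C}$ is $O(2^{-m/4})$ for the first integral. It vanishes for the second, by \eqref{nonres}.

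In the remaining part one factor has modulation at least $2^{k-2m-C}$. Estimate that factor in $L^2L^2$ by inverting $\Box$ or $\Box-1$. Put a remaining $z_i$ in $L^2L^\infty$ and the last factor in $L^\infty L^2$. The modulation cutoffs cost at most $2^{Cm}$, the powers of $2^k$ cancel, and Cauchy-Schwarz sums in $k$. This gives $2^{Cm}\theta$. Now optimize in $m$.
\end{proof}

\section{Proof of Proposition \ref{slow}}\label{sec:slow}

Assume that \eqref{slowb} holds on $[0,T]\subset[0,20L]$ with $\delta=1$ and some constant $M'$. We shall bound the sources in \eqref{lin}, and so obtain \eqref{slowb}, with constants independent of $M'$ once $\ka$ is small. The sources are smooth, so their norms on a short additional interval are arbitrarily small. The proposition then follows by continuity. Until Section \ref{sec:close}, constants may depend on $M'$.

\subsection{Elementary bounds}
Let $u$ stand for $\phi_s$ or $\pt_t\phi_s$. For $q\ge2$ and $2/q+4/r\le2$, Bernstein's inequality gives $\|P_ku\|_{L^qL^r}\ls2^{(2-2/q-4/r)k}\min(1,2^{-k}\ka)$. Together with $\dot H^1\subset L^{4,2}$ this yields
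\begin{equation}\label{e1}
\begin{gathered}
\|u\|_{L^2L^4}\ls1,\qquad\|u\|_{L^2L^8}\ls\ka^{1/2},\qquad\|u\|_{\mathcal Z}\ls\ka^{2/3},\\
\|u\|_{L^\infty L^{4,2}}\ls\ka,\qquad\|u\|_{L^2L^\infty}\ls\ka|\log\ka|.
\end{gathered}
\end{equation}
The first four bounds also hold for $\phi$. Put
\[
j_\mu=\Im(\bar\phi_s\pt_\mu\phi_s),\qquad V=\Delta^{-1}j_0,\qquad\nu(t)=\|\phi_s[t]\|_{L^{4,2}}^2.
\]
Since $\Delta^{-1}$ maps $L^{2,1}$ to $L^\infty$,
\begin{equation}\label{e2}
\|V(t)\|_\infty\ls\nu(t)\ls\ka^2,\qquad\int\nu\,dt\ls1,\qquad\|\nabla V\|_{L^1L^\infty}\ls\ka.
\end{equation}

The equation $(-\Delta+|\phi|^2)A_0=-\Im(\bar\phi\pt_t\phi)$ gives $\|\nabla A_0\|_2\ls\|\phi\|_4\|\pt_t\phi\|_2\ls\ka$. Also $\|\pt_tA_0\|_2\ls\|J_x\|_{4/3}\ls\ka^2$. By H\"older's inequality $L^2L^8\times L^\infty L^2$, the currents $J_x$ and $J_0-j_0$ are $O(\ka^{3/2})$ in $L^2L^{8/5}\subset L^2\dot H^{-1/2}$, and $J_0$ is $O(\ka^{1/2})$. From \eqref{CG} and interpolation,
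\begin{equation}\label{e3}
\begin{gathered}
\|\pt A\|_{L^\infty L^2}\ls\ka,\qquad\|A_0\|_{L^2\dot H^{3/2}}\ls\ka^{1/2},\qquad\|A\|_{\mathcal Z}\ls\ka^{2/3},\\
\|\Box A_x\|_{L^2\dot H^{-1/2}}+\|\pt_tA_0\|_{L^2\dot H^{1/2}}+\|A_0-V\|_{L^2\dot H^{3/2}}\ls\ka^{3/2}.
\end{gathered}
\end{equation}
At fixed time, each term of $(\Box-1)\phi$ is $O(\ka^2)$ in $L^{4/3}+L^2$. Also $\pt_tj_0=\dv j_x-\Im(\bar\phi_s(\Box-1)\phi_s)$. Therefore
\begin{equation}\label{e4}
\|(\Box-1)\phi_s\|_{L^\infty L^2}+\|(j_x,\nabla j_0)\|_{L^2L^2}+\|\pt_tj_0\|_{L^2\dot H^{-1}}\ls\ka^2,
\end{equation}
where the middle term is estimated by $L^\infty L^4\times L^2L^4$.

\subsection{The perturbative part}
Write $\Box_A-1=\Box^p-2iV\pt_t+\cR$, so that
\[
\cR=2i\big(A^\alpha\pt_\alpha+V\pt_t-\pi[\Af]\big)-i(\pt_tA_0)-A^\alpha A_\alpha.
\]

\begin{lemma}\label{rem}
We have $\|\cR z\|_\cN\ls\ka\|z\|_{\bS}$. If $z$ has frequency at most $2$, then $\|\cR z\|_\cN\ls\ka\|\nabla z\|_{\bS}+\ka^{4/3}\|z\|_{\bS}$.
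\end{lemma}

\begin{proof}
The $L^2H^{-1/2}$ bounds follow from \eqref{e3} by H\"older's inequality into $L^2L^{8/5}$. For $\pi[\Af]$ one uses $\|P_{<k}\Af\|_{L^2L^\infty}\ls2^{k/2}\ka$ instead. The last two terms of $\cR z$ are $O_{L^1L^2}(\ka^{4/3}\|z\|_{\bS})$, by $L^2L^{8/3}\times L^2L^8$ and $(L^3L^6)^3$. It remains to estimate the first order terms in $\bar N$. We split $A$ into its free, cubic and quadratic parts.

\emph{The free part} is handled by \eqref{G1}. For the second bound, use Lemma \ref{bil}(2) with $u=\nabla\bar P_kz$. Only frequencies $\gtrsim1$ of $\Af$ occur.

\emph{The cubic part} has source $|\phi|^2A$. Let $f_1,f_2,f_3$ have frequencies $k_1\ge k_2\ge k_3$, and let the output have frequency $k$. Use $L^4\times L^4\times L^\infty$ if $k=k_1+O(1)$, and $L^4\times L^4\times L^{12}$ with Bernstein's inequality otherwise. The gains are $2^{(k_3-k_1)/3}$ and $2^{(k+k_3-2k_1)/3}$ respectively. So the product maps $\mathcal Z^3$ to $\ell^1L^1L^2$, and the source has norm $\ls\ka^2$ there. The resulting $A_0$ is $O_{L^1L^\infty}(\ka^2)$. The resulting $A_x$ is handled by Duhamel's formula and \eqref{G2}.

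\emph{The quadratic part} is $\bA(\phi,\phi)$. The term $\bA_0(\phi_s,\phi_s)=V$ has been removed. Lemma \ref{bil}(3) and \eqref{G3} bound the other terms by $\ka\|z\|_{\bS}$.

Now let $z$ have frequency at most $2$. For $\bA_x(\phi_s,\phi_s)$, repeat the proof of Lemma \ref{bil}(3) with part (2) in place of \eqref{G2}. This gives $\ka\|\nabla z\|_{\bS}$. Let $\phi_l=\Pi(4\nabla)\phi$, which has frequency at most $1/2$. Then $\|\phi-\phi_l\|_{\bS}\ls\ka$, so \eqref{G3} gives $\ka^2\|z\|_{\bS}$ for all remaining terms except $\bA(\phi_l,\phi_f)$ and $\bA(\phi_f,\phi_l)$.

These two have frequency at least $1/2$. Their time components are $O_{L^2L^2}(\ka^{3/2})$, and $z\in L^2L^\infty$. In their spatial components $\cP$ lets us move the derivative onto $\phi_l$, so they are $O_S(\ka^2)$ by Lemma \ref{bil}(1). Estimate \eqref{G1} applies, and its paraproduct term vanishes.
\end{proof}

The commutator of $\Pi_\lambda=\Pi(\nabla/\lambda)$, $\lambda\le1$, with a function is $\lambda^{-1}$ times an average of translated products with its gradient. So Lemma \ref{bil}(2) gives
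\begin{equation}\label{com}
\|[\Pi_\lambda,\pi[\Af]]z\|_\cN\ls\lambda^{-1}\ka\|\nabla\bar P_{\le C}z\|_{\bS}.
\end{equation}
Let $[\phi]=\|\nabla\phi_s\|_{\bS}+\|\phi_f\|_{\bS}$. By \eqref{e2}, $[\Pi,V]\pt_t(\phi-\phi_l)=O_\cN(\ka[\phi])$. The term $[\Pi,V]\pt_t\phi_l$ involves only frequencies $\ge1/2$ of $V$, which are $O_{L^2L^2}(\ka^2)$ by \eqref{e4}. With Lemma \ref{rem} we conclude that
\begin{equation}\label{split}
\begin{aligned}
&(\Box^p-2iV\pt_t)\phi_s,\qquad(\Box^p-2iV\pt_t)\phi_f,\qquad(\Box^p-2iV\pt_t)\nabla\phi_s-2i\nabla V\pt_t\phi_s\\
&\text{are all }O_\cN\big(\ka[\phi]+\ka^{4/3}\|\phi\|_{\bS}\big).
\end{aligned}
\end{equation}

\subsection{The nonrelativistic part}
We claim that
\begin{equation}\label{nu}
\int_0^T\nu\,dt\le C(M),\qquad\text{independently of }M'.
\end{equation}
The frequencies of $\Af$ below $1/L$ are $O_{L^1L^\infty}(\ka)$ on $[0,T]$. For the others use Lemma \ref{bil}(2) and Cauchy-Schwarz. This gives
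\[
\|\pi[\Af]\phi_s\|_\cN\ls\ka^2(\log L)^{1/2}\le\ka^{1/2}.
\]
By \eqref{split}, \eqref{e2} and \eqref{e4}, it follows that $((\pt_t+iV)^2+\jb\nabla^2)\phi_s=O_\cN(\ka^{1/2})$. Set
\[
\psi=\jb\nabla^{-1}(\pt_t+iV)\phi_s,\qquad U=\tfrac12e^{it}\big(\phi_s+i\psi,\ \overline{\phi_s-i\psi}\big).
\]
Then $|U_1|^2-|U_2|^2=-\Im(\bar\phi_s\psi)$, and $\psi-\pt_t\phi_s$ is $O(\ka)$ in $L^\infty L^2\cap L^2L^{4,2}$. Hence $V-V[U]=O_{L^2L^4}(\ka)$. The commutator $[V,\jb\nabla^{-1}]$ is controlled by \eqref{e2}. So
\[
i\pt_tU=\omega U+\cV(U)+O_\cN(\ka^{1/2}),
\]
and all frequencies are at most $20$. By \eqref{lin}, the Duhamel integral of the error is $O(\ka^{1/2})$ in $L^3_{t,x}\cap L^2L^{4,2}$. Moreover $\|U(0)\|_2\le CM$ and $\|\nabla U(0)\|_2\ls\ka$. Proposition \ref{SP} and the Strichartz estimates give $\|U\|_{L^2L^{4,2}}\le C(M)$, which is \eqref{nu}.

\subsection{Closing the bootstrap}\label{sec:close}
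With absolute constants, $\|V\|_\infty\ls\nu$ and
\[
\|\nabla V\pt_t\phi_s\|_2\ls\|\nabla j_0\|_{4/3}\|\pt_t\phi_s\|_4\ls\nu\|\nabla\phi_s[t]\|_2.
\]
Apply \eqref{lin} to \eqref{split} on $[0,t]$, and use Gronwall's inequality with \eqref{nu}. The $L^2L^2$ norms of the terms containing $V$ are negligible, since $\|\nu\|_{L^2}\ls\ka$. We obtain
\[
\ka\|\phi\|_{\bS}+[\phi]\le C(M)\delta\ka+C(M')\ka^{1/3}\big(\ka\|\phi\|_{\bS}+[\phi]\big).
\]
This proves the bounds for $\phi$ in \eqref{slowb}. Finally, Lemma \ref{bil}(1), \eqref{G4} and the cubic bound in Lemma \ref{rem} give
\[
\|\Box A_x\|_{N\cap L^2\dot H^{-1/2}}\le C\|\phi\|_{\bS}[\phi]+C(M')\ka^{3/2},
\]
which proves the bound for $A_x$. \qed

\section{Proof of the trilinear estimate \eqref{trib}}\label{sec:tri}

Constants now depend on $M$. Keep $A$ and $V$ fixed, and divide $\phi$ and $w$ by $\delta$. The new fields solve the same linear equations. By \eqref{slowb} they obey \eqref{e1}, \eqref{e4} and \eqref{split}, with $j$ formed from the new $\phi_s$. So it suffices to prove \eqref{trib} with $\delta=1$ from these facts and \eqref{e2}, \eqref{e3}. Put
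\[
\gamma=\ka+\rho,\qquad\lambda=\ka^{1/4},\qquad\phi^\flat(t)=\phi_s(t-\pi/2).
\]

\step1 \emph{Comparison of $w$ with $\phi^\flat$.} By \eqref{e4}, $(\pt_t^2+1)\phi_s=\Delta\phi_s+O_{L^\infty L^2}(\ka^2)$. Solving this over a quarter period shows that $q=\pt_t\phi^\flat-\phi$ and $q=\phi^\flat+\pt_t\phi$ satisfy
\begin{equation}\label{quarter}
\|q\|_{L^\infty L^2}\ls\ka,\qquad\|\Pi_\lambda q\|_{L^\infty L^2}\ls\ka^{5/4}.
\end{equation}
The time shift changes $V$ by $O_{L^2L^4}(\ka^2)$. It changes $P_{\le0}\Af$ by a free wave with $\ell^1$ data of size $\ka$. So \eqref{split} and Lemmas \ref{bil}(2) and \ref{rem} give $(\Box_A-1)\phi^\flat=O_\cN(\ka^{4/3})$.

Let $\zeta(t)$ rise from $0$ to $1$ on $[L,2L]$. Let $\varphi(x)$ be a cutoff equal to $1$ for $|x|\le30L$ and supported in $|x|\le50L$. Write $\mathcal D=n^\mu D_\mu+h$. Define $z$, with zero data, by
\begin{align*}
(\Box_A-1-\varphi\mathsf d\mathcal D)z={}&\varphi\zeta\mathsf d(\mathcal D\phi^\flat-\phi)-\zeta(\Box_A-1)\phi^\flat\\
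&-\varphi\big(2\zeta'D_t+\zeta''+\mathsf dn^0\zeta'\big)(w-\phi^\flat).
\end{align*}
Where $\varphi=1$, this is the equation satisfied by $\zeta(w-\phi^\flat)$. By finite speed of propagation, $w=\phi^\flat+z$ on the support of $\chi$.

We have $(\mathcal D-\pt_t)\phi^\flat=O_{L^\infty L^2}(\ka^2)$. By \eqref{quarter}, the right side is therefore
\[
\varphi\zeta\mathsf d(\pt_t\phi^\flat-\phi)+O_\cN(\rho+\ka^{4/3}).
\]
Estimate \eqref{lin}, Lemma \ref{rem} and Gronwall's inequality give the first bound in
\begin{equation}\label{zb}
\|z\|_{\bS}\ls\gamma,\qquad\|\Pi_\lambda z\|_{\bS}\ls\rho+\ka^{5/4}.
\end{equation}
For the second, note that $\cR z$ and $\varphi\mathsf d(\mathcal D-\pt_t)z$ are $O_\cN(\ka\gamma)$. Apply $\Pi_\lambda$ to the equation. By \eqref{com}, \eqref{e2} and $L^{-1}\le\ka$, its commutators with $\pi[\Af]$, $V$ and $\varphi\mathsf d$ contribute $O_\cN(\ka\gamma/\lambda)$. Now use \eqref{quarter} and Gronwall's inequality again.

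The functions $z,\phi_f,\nabla\phi_s$ have sizes $\gamma,\ka,\ka$. By their equations and $L^{-1/2}\le\ka^{1/2}$, their images under $\Box^p$ are smaller by a factor $\ka^{1/3}$ in $L^2H^{-1/2}$. Extend them to all times by solving with $\Box^p$ and the truncated source, followed by a frequency cutoff in the case of $\nabla\phi_s$. After normalization they satisfy the hypotheses of Lemma \ref{gain} with $\theta=\ka^{1/3}$.

\step2 \emph{The test field.} Integration by parts turns the integral in \eqref{trib} into
\begin{equation}\label{lie}
\iint a_\nu\big(J^\nu[w]-J^\nu[\phi]\big)+\mathsf d\chi^\mu A_\mu\Im\big(\bar w(\mathcal Dw-\phi)\big),\qquad a_\nu=\chi^\mu\pt_\mu A_\nu+\pt_\nu\chi^\mu A_\mu.
\end{equation}
Let $b$ denote any sum of terms of the form $\pt\chi\cdot A$. Then $\|\pt b\|_{L^\infty L^2}\ls\ka/L$, and so $\|\pt b\|_{L^2L^2}\ls\ka^{3/2}$. With $H^\mu=\chi^\mu A_x$, the Coulomb condition and \eqref{e3} give
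\begin{equation}\label{test}
\begin{gathered}
a_x=\pt_\mu H^\mu+b,\qquad\dv H^\mu=b,\qquad a_0=O_{L^2\dot H^{1/2}}(\ka^{3/2})+b,\\
\|\pt H^\mu\|_{N^*}\ls\ka,\qquad\|\Box H^\mu\|_{L^2H^{-1/2}}\ls\ka^{3/2}.
\end{gathered}
\end{equation}
Only the $X_\infty^{1/2}$ bound needs comment. At modulations $2^l\le1/L$ it follows from the energy bound and the time support. At higher modulations the bound for $\pt b$ handles the term $\pt\chi\cdot A$. In $\chi\pt A$, the part of $\chi$ with spacetime frequency $\ll2^l$ preserves the modulation, and the rest of $\chi$ is $O_{L^2L^\infty}(2^{-l}L^{-1/2})$.

We show that \eqref{lie} is $O(\ka^{1+c}\gamma^2+\ka^2\rho)$, which implies \eqref{trib}. Insert $w=\phi^\flat+z$ and $\phi=\phi_s+\phi_f$. Below, $u$ denotes a time translate of $\phi_s$ or $\pt_t\phi_s$, and $v$ denotes $z$ or $\phi_f$.

\step3 \emph{The time component and the last term.} Both are paired with a function $\alpha$, equal to $a_0$ or $\mathsf d\chi^\mu A_\mu$. By \eqref{test} and \eqref{e1},
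\[
\|\alpha\|_{L^2\dot H^{1/2}+L^2\dot H^1}\ls\ka^{3/2},\qquad\|\alpha u\|_{L^1L^2}\ls\ka^2.
\]
Here we used $L^2L^{8/3}\times L^2L^8$ and $L^1L^4\times L^\infty L^4$. Let $\mathcal Y=L^2\dot H^{-1/2}\cap L^2\dot H^{-1}$, which contains $L^2L^{8/5}\cap L^2L^{4/3}$. Let $q$ stand for $v$, $\pt_tv$ or $\mathcal Dw-\phi$. The last one equals $\pt_tz+(\pt_t\phi^\flat-\phi)+O_{L^\infty L^2}(\ka\gamma)$ on the support of $\chi$. By \eqref{quarter} and \eqref{zb} we may therefore assume
\[
\|q\|_{L^\infty L^2}\ls\gamma,\qquad\|\Pi_\lambda q\|_{L^\infty L^2}\ls\rho+\ka^{5/4}.
\]
Up to conjugation, $\alpha$ multiplies four kinds of terms.
\begin{itemize}
\item The difference $j_0(t-\pi/2)-j_0(t)$ is $O_{\mathcal Y}(\ka^2)$ by \eqref{e4}.
\item Products $vq$ are $O_{\mathcal Y}(\gamma^2)$.
\item The term $A_0(|w|^2-|\phi|^2)$ is $O_{\mathcal Y}(\ka\gamma(1+\gamma))=O_{\mathcal Y}(\gamma^2)$.
\item In a product $uq$, the part $u\Pi_\lambda q$ contributes $\ka^2(\rho+\ka^{5/4})$ to the integral. The rest is $O_{\mathcal Y}(\lambda^{-1}\ka|\log\ka|\gamma)$. Indeed, if $u$ has frequency $\ll\lambda$, the product has frequency $\gtrsim\lambda$ and we put $u$ in $L^2L^\infty$. The other frequencies of $u$ are $O(\ka/\lambda)$ in $L^2L^4\cap L^2L^8$.
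\end{itemize}
All four contributions are acceptable.

\step4 \emph{The spatial components.} The term $a_x\cdot A_x(|w|^2-|\phi|^2)$ contributes $\ka^2(\ka^{4/3}+\gamma^2)$, by $L^\infty L^2\times(L^3L^6)^3$.

For the terms quadratic in $v$, write
\[
a_x=\cP\pt_\mu H^\mu+\cP b+\nabla\Delta^{-1}\dv a_x.
\]
The first summand contributes $\ka^{1+c}\gamma^2$ by Lemma \ref{gain}. The other two are $O_{L^2L^4}(\ka^{3/2})$, and $\bar v\nabla v=O_{L^2L^{4/3}}(\gamma^2)$.

In the mixed terms $u$ is a translate of $\phi_s$, and
\begin{equation}\label{mixed}
\iint a_x\cdot\Im(\bar u\nabla v+\bar v\nabla u)=\iint2a_x\cdot\Im(\bar v\nabla u)-\dv a_x\,\Im(\bar uv).
\end{equation}
Lemma \ref{gain} bounds the contribution of $\pt_\mu H^\mu$ to the first term by $\ka^{2+c}\gamma$. The rest is $O(\ka^{5/2}\gamma)$, since $\|v\nabla u\|_{L^2L^{4/3}}+\|uv\|_{L^2L^2}\ls\ka\gamma$.

There remains
\[
\iint a_x\cdot\big(j_x(t-\pi/2)-j_x(t)\big)=\int_0^{\pi/2}\iint\pt_ta_x(t)\cdot j_x(t-t')\,dx\,dt\,dt'.
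\]
By \eqref{test}, $\pt_ta_x=\pt_kh_k+O_{L^2H^{-1/2}}(\ka^{3/2})$, where $h_k=\pt_kH^0+\pt_tH^k$. The error contributes $\ka^{7/2}$ by \eqref{e4}. In the main term move $\pt_k$ onto $j_x$. The result has the form \eqref{mixed}, with $h_k$ in place of $a_x$ and $v=\pt_ku$. Since $\dv h_k=\pt b$, the same estimates give $\ka^{3+c}$. \qed

\section{The Schr\"odinger-Poisson system}\label{sec:SP}

\subsection{Scattering in $L^2$}
The next argument combines the interaction Morawetz estimate and the almost conserved energy of \cite{CKSTT} with a two-body smoothing estimate.

\begin{lemma}\label{L2}
Every $L^2$ solution of $i\pt_tu+\frac12\Delta u=\cV(u)$ is global and lies in $L^3(\R^{4+1})$.
\end{lemma}

\begin{proof}
The local theory in $L^2$ and the conservation of mass are standard. The pseudoconformal transformation preserves the system and the $L^3$ norm, and it maps $t=\pm\infty$ to a finite time. So it suffices to prove global existence.

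Let $\delta=\sup_{[0,T]}\|\nabla\jb\nabla^{-1}u\|_2$, where $[0,T]$ lies in the lifespan. By scaling, the initial value $\delta_0$ of this norm is as small as we wish. Constants depend only on the mass. We show that
\begin{equation}\label{ac}
\delta^2\ls\delta_0^2+\delta^{7/3}\qquad\text{if $\delta$ is small}.
\end{equation}
Then $\delta\ls\delta_0$ throughout, which gives a uniform time of local existence. By approximation we may assume that $u$ is smooth. Write $V=V[u]$.

\step1 \emph{A quadrilinear bound.} Let $k(z)=|z|^{-3/2}\jb z^{-3/2}$ and $\Gamma(z)=|z|^{-7/2}\jb z^{-20}$, and put
\[
[f,f']=\int_0^T\iint k(x-y)|f(x)|^2|f'(y)|^2\,dx\,dy\,dt,\qquad\|f\|_*=[f,f]^{1/4}.
\]
The weight $k$ is comparable to a positive superposition of Gaussians. So $[f,f']\ls\|f\|_*^2\|f'\|_*^2$, and $\|\cdot\|_*$ is equivalent to a translation invariant norm. We have
\[
\iint\big||x|^{-2}-|x'|^{-2}\big|\,\Gamma(x-x')|f(x)f'(x')|\,dx\,dx'\ls\|k^{1/2}f\|_2\|k^{1/2}f'\|_2.
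\]
Indeed, the part of $|x|^{-2}$ away from the origin has gradient $O(\jb x^{-3})$. For the part near the origin use the Stein-Weiss inequality $\||x|^{-5/4}|\nabla|^{-1/2}f\|_2\ls\||x|^{-3/4}f\|_2$. It follows that, for $\tilde V=|x|^{-2}*(f_1f_2)$,
\begin{equation}\label{quad}
\int_0^T\iint|\tilde V(x)-\tilde V(x')|\,\Gamma(x-x')|f_3(x)f_4(x')|\,dx\,dx'\,dt\ls\prod_{i=1}^4\|f_i\|_*.
\end{equation}

\step2 \emph{Smoothing for small components.} Let $a_l=(4^l+|z|^2)^{1/2}$ and $M_l\Psi=-i(\nabla a_l\cdot\nabla\Psi+\dv(\Psi\nabla a_l))$. On $\R^4$,
\[
\jb{i[-\Delta,M_l]\Psi,\Psi}\gtrsim2^{-l}\int_{|z|\le2^l}|\nabla\Psi|^2+\int a_l^{-3}|\Psi|^2.
\]
The operator $\mathcal B=\sum_{j\ge0}\sum_{l\ge-j}2^{-2j-l/2}\bar P_jM_l\bar P_j$ has kernel $O(\Gamma(z-z'))$. Moreover
\begin{align*}
\jb{i[-\Delta,\mathcal B]\Psi,\Psi}&\gtrsim\int\jb z^{-3}|\bar P_0\Psi|^2+\sum_{j\ge1}2^{-2j}\int(2^{-j}+|z|)^{-3/2}|\nabla\bar P_j\Psi|^2\\
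&\gtrsim\sum_j\int k|\bar P_j\Psi|^2\gtrsim\int k|\Psi|^2.
\end{align*}
The second inequality uses the reproducing formula for $\bar P_j\Psi$. The third is the Littlewood-Paley inequality for the Muckenhoupt weight $k$.

Let $f=m(\nabla)u_i$, where the symbol $m$ is smooth, constant near infinity and zero at the origin. Then $\|f\|_2\ls\delta$, and $f$ solves the linear equation with potential $\pm V$ and source $\pm[m,V]u_i$. Differentiate $\jb{\mathcal B\Psi,\Psi}$ in time, where $\Psi=f(x)f(y)$ and $\mathcal B$ acts in $z=x-y$. The potential enters only through commutators. In each error term, Cauchy-Schwarz in the variable of the other particle gives $\delta^2$, and \eqref{quad} bounds what is left. Since $\|f\|_*+\|\Gamma*|f|\|_*\ls\|f\|_*\ls\|u\|_*$, we obtain $\|f\|_*^4\ls\delta^4+\delta^2\|u\|_*^3\|f\|_*$.

Let $\mathsf x=\|u\|_*$, and let $\mathsf y$ be the sum of $\|f\|_*$ over the finitely many such $f$ used below. We have shown that
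\begin{equation}\label{yx}
\mathsf y\ls\delta+\delta^{2/3}\mathsf x.
\end{equation}

\step3 \emph{The interaction Morawetz estimate.} The function $v=\Pi u$ solves the system with source $(V-V[v])\bq v+[\Pi,V]\bq u$. Consider
\[
\mathcal M=\iint|v(y)|^2\,\Im(\bar v\cdot\nabla v)(x)\cdot\frac{x-y}{|x-y|}\,dx\,dy=O(\delta).
\]
As usual, the linear part of $\mathcal M'$ is at least $c\iint|v(x)|^2|v(y)|^2|x-y|^{-3}$. With $e=-\nabla V[v]$, the force density is $e\dv e=\dv(e\otimes e-\frac12|e|^2I)$. Its contribution is
\[
\iint\frac{|v(y)|^2}{|x-y|}\Big(\tfrac32|e|^2-|e^\perp|^2\Big)(x)\,dx\,dy\ge0,
\]
where $e^\perp$ is the part of $e$ orthogonal to $x-y$. So the attraction between the species does no harm.

Each term of $V-V[v]$ contains a factor $(1-\Pi)u$, and $|z|^{-3}*|v|^2\ls k*|u|^2$. So the force $|v|^2\nabla(V-V[v])$ contributes $O(\mathsf x^3\mathsf y)$. After an integration by parts, and using $|z|^{-1}*|v|^2\ls\delta$, the commutator contributes at most
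\[
C\int_0^T\int|[\Pi,V]u|\,(|\nabla v|+\delta|v|)\ls\mathsf x^3\mathsf y+\delta\mathsf x^4,
\]
by \eqref{quad}. Since $\mathsf x\ls\|v\|_*+\mathsf y$, we get $\mathsf x^4\ls\delta+\mathsf x^3\mathsf y+\delta\mathsf x^4+\mathsf y^4$. With \eqref{yx},
\[
\mathsf x\ls\delta^{1/4},\qquad\mathsf y\ls\delta^{11/12}.
\]

\step4 \emph{The energy.} Let $m\simeq\min(|\xi|^2,1)$ be smooth, equal to $|\xi|^2$ for $|\xi|\le2$ and constant near infinity. Then
\[
\mathsf E=\tfrac12\jb{mu,u}+\tfrac12\|\nabla V[v]\|_2^2\simeq\|\nabla\jb\nabla^{-1}u\|_2^2.
\]
With $\mathsf Q(u)=\frac12\jb{i[V[u]\bq,m]u,u}$, a computation gives
\[
\mathsf E'=\mathsf Q(u)-\mathsf Q(v)+2\int V[v]\,\Im(\bar v\cdot[\Pi,V]u).
\]
Hardy's inequality gives $\|V[v]\|_\infty\ls\delta^2$, so the last term integrates to $O(\delta^2\mathsf x^4)$. Each quadrilinear term of $\mathsf Q(u)-\mathsf Q(v)$ has a factor of frequency at least $1$. It therefore has a second factor of frequency at least $1/3$. By \eqref{quad} these terms integrate to $O(\mathsf x^2\mathsf y^2)=O(\delta^{7/3})$. This proves \eqref{ac}.
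\end{proof}

\subsection{Proof of Proposition \ref{SP}}
We use concentration compactness, as in \cite{KSV}. Suppose that the proposition fails along a sequence $u_n$ with $\ep_n\to0$. We may assume that the data have frequency at most $1$. For such functions the refined Strichartz inequality \cite[Lemma 4.6]{CGM} and H\"older's inequality give, for some $\theta>0$,
\[
\|e^{-it\omega}f\|_{L^3_{t,x}}\ls\|f\|_2^{1-\theta}\Big(\sup_Q|Q|^{-1/2}\|e^{-it\omega}P_Qf\|_{L^\infty_{t,x}}\Big)^\theta,
\]
where $Q$ runs over dyadic cubes. The usual extraction of weak limits \cite[Section 4]{KV} gives, along a subsequence,
\[
e^{-it\omega}u_{0,n}=\sum_{j\le J}T_n^j\big(e^{-it\omega_n^j}f^j\big)+r_n^J,\qquad\sum_j\|f^j\|_2^2\le M^2,\qquad\lim_J\limsup_n\|r_n^J\|_{L^3_{t,x}}=0.
\]
Here, omitting $j$,
\begin{gather*}
T_nU=h_n^2e^{i(x\cdot\xi_n-t\omega(\xi_n))}U\big(h_n^2(t-t_n),\,h_n(x-x_n-(t-t_n)\nabla\omega(\xi_n))\big),\\
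\omega_n(\eta)=h_n^{-2}\big(\omega(\xi_n+h_n\eta)-\omega(\xi_n)-h_n\eta\cdot\nabla\omega(\xi_n)\big).
\end{gather*}
Distinct profiles have diverging scales, frequencies or positions. As $\nabla\omega$ is bi-Lipschitz, this gives $T_n^jU\,T_n^kU'\to0$ in $L^{3/2}_{t,x}$ for $j\ne k$ and $U,U'\in L^3_{t,x}$. Approximating $V[U]$ in $L^{3/2}L^6$ by compactly supported functions, we also get $V[T_n^jU]\,T_n^kU'\to0$ in $L^1L^2$.

Since $\nabla u_{0,n}\to0$, we have $h_n,\xi_n\to0$. So $\omega_n\to|\eta|^2/2$ locally uniformly. By the uniform dispersive estimate, $e^{-it\omega_n}f\to e^{it\Delta/2}f$ in $L^3(\R^{4+1})$ for every $f\in L^2$.

We may assume that $s_n=-h_n^2t_n$ converges to some $s_\infty\in[-\infty,\infty]$. By the local theory and Lemma \ref{L2}, there is a global solution $U\in L^3_{t,x}$ of
\[
U=e^{it\Delta/2}f-i\int_{s_\infty}^te^{i(t-t')\Delta/2}\cV(U)\,dt'.
\]
Define $U_n$ by the same right side, with $e^{-it\omega_n}$ and $s_n$ in place of $e^{it\Delta/2}$ and $s_\infty$. By dominated convergence, $U_n\to U$ in $L^3_{t,x}$.

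The function $\tilde u_n=\sum_{j\le J}T_n^jU_n^j+r_n^J$ has data $u_{0,n}$ and source $\sum_j\cV(T_n^jU^j)$. By orthogonality and the small data bound, $\limsup_n\|\tilde u_n\|_{L^3}$ is bounded uniformly in $J$. By orthogonality again, the source differs from $\cV(\tilde u_n)$ by a term that tends to zero in $L^1L^2$ as $n\to\infty$ and then $J\to\infty$. Split time into boundedly many intervals on which $\tilde u_n$ is small in $L^3$. The Strichartz estimates then show that $u_n-\tilde u_n$ is small in $L^3$. This contradicts $\|u_n\|_{L^3}\to\infty$. \qed

\section{Proof of Proposition \ref{reg}}\label{sec:reg}

By finite speed of propagation it suffices to extend a smooth solution across each point of the final time slice. Translate that point to the origin and reverse time, so that the solution is smooth for small $t>0$. Let $\cC=\{|x|\le t\}$, and let $e_0$ be the total energy.

The energy in $\{|x|\le t+a\}$ is nondecreasing in $t$ for each $a\ge0$. It follows that the energy in $\{t\le|x|\le Rt\}$ tends to zero with $t$, for every $R$.

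Consider rescalings $\ep_i(A,\phi)(\ep_i\,\cdot)$ of the Coulomb solution, with $\ep_i\to0$. They have mass parameter $\ep_i$, are bounded in $L^\infty L^4$, and have gradients bounded in $L^\infty L^2$. Along a subsequence they converge in $L^2_{\rm loc}(t>0)$, and all quadratic expressions in $(D\phi,F)$ converge as measures. We call these limits a \emph{tangent}. The limit $\mathbb T$ of the stress-energy tensors is divergence free, supported in $\cC$, and satisfies the dominant energy condition. The limit of $\phi$ vanishes outside $\cC$. By a diagonal argument, a blow-up of a tangent at the origin is again a tangent. Call a tangent \emph{null} if $\phi\to0$ and $\mathbb T$ is supported in $\pt\cC$.

\step1 \emph{The structure of null tangents.} Let $\ell=(1,x/|x|)$. Testing $\dv\mathbb T=0$ with multiples of $t-|x|$ gives $\mathbb T(\ell,\cdot)=0$. The dominant energy condition and the conservation law then force
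\begin{equation}\label{null}
\mathbb T=\ell\otimes\ell\;dt\,d\mu(x/|x|)\quad\text{on }\pt\cC,\qquad\mu(\mathbb S^3)\le e_0.
\end{equation}

\step2 \emph{Every tangent is null.} Use hyperboloids with vertex $(-\epsilon,0)$. For $\tau>\epsilon$ they meet $\cC$ in compact subsets of $\{t>0\}$. Derive \eqref{mono} for the rescaled solutions, inserting a cutoff in $y$ that equals $1$ on $\cC$. The additional terms are supported outside $\cC$ and vanish in the limit.

The limit energy $\mathcal H_\epsilon(\tau)$ is therefore nonincreasing. The measure $\mathcal H_\epsilon\,d\tau$ is comparable to the push-forward of $\mathbb T(\pt_\tau,\pt_\tau)$ under $\tau$. In particular $\mathcal H_\epsilon(2\epsilon)\ls e_0$. Letting $\epsilon\to0$, we find that the limit of
\[
\tau^{-1}\big(|\sD\phi|^2+\tau^{-2}|\phi|^2+|E|^2\big)
\]
has finite mass in the open cone. This mass is scale invariant. So it vanishes for any blow-up of the tangent.

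For such a blow-up, $\phi\to0$ locally in $L^2_\tau L^4_y$ in the open cone. The energy bounds it locally in $L^\infty_\tau L^4_y$, so $\phi\to0$ in $L^4_{\rm loc}$ there. The weak limit of $F$ is a free Maxwell field of finite energy supported in $\cC$, and hence is zero. Now pass to the limit in
\[
\pt^\beta(A^\alpha F_{\beta\alpha})=A^\alpha J_\alpha+|B|^2-|E|^2,\qquad\tfrac12\Box|\phi|^2=|\sD\phi|^2-|D_\tau\phi|^2+\ep_i^2|\phi|^2.
\]
We find that $B$ and $D_\tau\phi$ also tend to zero locally in $L^2$ in the open cone. So the blow-up is null.

For a null tangent, \eqref{null} gives $\mathcal H_\epsilon(\tau)\ls e_0\epsilon/\tau$. Thus, for the original tangent and any $\delta>0$, there are arbitrarily small $\epsilon$ with $\mathcal H_\epsilon(\epsilon/\delta)\ls\delta e_0$. By monotonicity this bound persists for larger $\tau$. Let $\epsilon\to0$ and then $\delta\to0$. The original tangent is null.

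\step3 \emph{Boosts.} Fix $\delta$ so that $\delta e_0$ is much smaller than the small data threshold. We claim that each $p\in\cC$ with $1\le t(p)\le2$ lies in the interior of a cone $p'+\cC$, $t(p')>0$, with the following property. There is a unit timelike vector $n$ such that $|n\cdot\ell|\le\delta$ on $\pt\cC\cap(p'+\cC)$.

If $p$ is interior to $\cC$, take $p'$ interior as well, so that the intersection is empty. If $p=t(1,y)$ with $|y|=1$, take $p'=t(1-e^{-2\theta},y)$ and $n=(\cosh\theta,y\sinh\theta)$. A generator with direction $y'$ meets $p'+\cC$ only if $y\cdot y'\ge1-e^{-2\theta}$. In that case $|n\cdot\ell|\le2e^{-\theta}$, which proves the claim.

Finitely many of these cones cover $\Omega_1$ for some $\eta>0$, where $\Omega_t=\{t\le t'\le2t,\ |x|\le(1+\eta)t'\}$. Consider the scale invariant quantity
\[
\Lambda(t)^2=t\int_{\Omega_t}|\pt F|^2+|D^2\phi|^2.
\]
Rescale so that $t=1$, and let $R$ be large. Below, $C$ depends on the finitely many cones and frames, but not on $R$. In the frame of $n$, slice $p'+\cC$ by balls of radius between $R$ and $2R$. By \eqref{null}, their average energy in that frame is at most $\delta e_0+o(1)$ as the original scale $t$ tends to zero. Their average $\|\phi\|_2^2$ is $o(1)$.

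Choose a ball on which these two quantities and the second derivatives are bounded by a constant times their averages. Extend the data by Lemma \ref{ext}, and apply the bound of Section \ref{small} towards $p'$. For all sufficiently small $t$, depending on $R$, this gives
\[
\Lambda(t)\le\frac CR\sup_{Rt/C\le t'\le CRt}\Lambda(t')+C.
\]
Taking $R\ge2C$, we conclude that $\Lambda$ is bounded as $t\to0$.

\step4 \emph{Conclusion.} By Sobolev's inequality the rescaled energy densities are bounded in $L^{5/3}(\Omega_1)$. So $\mathbb T$ is absolutely continuous there, and $\mu=0$ in \eqref{null}. Hence, for some small $t$, the data on $\{|x|\le2t\}$ have small energy and small $t^{-1}\|\phi\|_2$. Their extension has a global smooth solution. Up to gauge, it agrees with ours near the origin for $t>0$, and so provides the required continuation. \qed

\end{document}
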